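\documentclass{amsart}
\usepackage{amssymb,enumerate,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\title{Almost all homology of $\Out(F_n)$ lies near the top degree}
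\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but a vanishing proportion of the rational homology of $\Out(F_n)$ lies within $4\log n$ degrees of the virtual cohomological dimension, and we determine its total dimension up to a polynomial factor. The same results hold for $\Aut(F_n)$ and with determinant coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\chi(\Out(F_n))$ denote the alternating sum of the rational Betti numbers of $\Out(F_n)$. Borinsky--Vogtmann \cite[Theorem 1.1]{BV23}, building on \cite{BV20}, proved that
\begin{equation}\label{eq:BV}
\chi(\Out(F_n))\sim -e^{-1/4}\,\frac{(n/e)^n}{(n\log n)^2}.
\end{equation}
This forces $\Out(F_n)$ to have a great deal of homology, but it says neither how much there is nor in which degrees it lies. The homology vanishes above the virtual cohomological dimension $2n-3$ (Culler--Vogtmann \cite{CV}) and in positive degrees up to $\frac45 n-1$ (Hatcher--Vogtmann \cite{HVrat}, Galatius \cite{Galatius}). That leaves about $\frac65 n$ possible degrees.

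There is some evidence that one should look near the top. Kupers--Miller--Patzt \cite{KMP}, who compare the situation with Farb's \emph{dark matter problem} for mapping class groups, proved that all Morita classes are nonzero. This gives one class in degree $2n-4$ for each even $n\geq4$. Computer calculations have found top-degree classes for $n=7,8,9$ (Bartholdi \cite{Bartholdi}, Grego--V\'itek--Willwacher \cite{GVW}), and the top $\ell^2$-Betti number is nonzero (Gaboriau--No\^us \cite{GN}). None of these results constrains the bulk of the homology. Our main result locates it.

\begin{atheorem}\label{athm:where}
Let $\Gamma_n$ be $\Out(F_n)$ or $\Aut(F_n)$. For all sufficiently large $n$,
\[\sum_{d\,\leq\, 2n-4\log n}\dim H_d(\Gamma_n;\Q)\;\leq\;\frac{1}{\sqrt n}\,\sum_{d}\dim H_d(\Gamma_n;\Q).\]
More generally, for fixed $c\geq1$, the proportion of $H_*(\Gamma_n;\Q)$ lying in degrees at most $2n-c\log n$ is at most $n^{1+c-c\log c+o(1)}$.
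\end{atheorem}

The graph complexes normally used to compute this homology are exponentially larger than \eqref{eq:BV}, so a priori the Euler characteristic could miss all but an exponentially small part of the homology. We show that it does not.

\begin{atheorem}\label{athm:size}
As $n\to\infty$,
\[(e^{-1/4}-o(1))\,\frac{(n/e)^n}{(n\log n)^2}\;\leq\;\dim H_*(\Out(F_n);\Q)\;\leq\;\dim H_*(\Aut(F_n);\Q)\;\leq\;(e^{-1/4}+o(1))\,(n/e)^n .\]
In particular, the total Betti number of $\Out(F_n)$ is at most $(1+o(1))(n\log n)^2\,|\chi(\Out(F_n))|$.
\end{atheorem}

The new part is the last inequality. The first follows from \eqref{eq:BV}, and the second is due to Kawazumi \cite{Kawazumi}.

To prove these theorems, we filter the spine of Auter space by the valence of the basepoint. By the degree theorem of Hatcher--Vogtmann \cite{HVcerf}, each filtration quotient has homology in a single degree, so these homology groups form a chain complex computing $H_*(\Aut(F_n);\Q)$. The filtration was designed for studying low degrees, but we use it near the top degree. The dimension of each chain group is, up to sign, an Euler characteristic, and can therefore be computed exactly. We find that the whole complex is only polynomially larger than \eqref{eq:BV}, and that it is concentrated in logarithmic codimension.

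The argument also applies to the determinant representation $\Q^{\det}$. For these coefficients, \eqref{eq:BV} holds with $e^{1/4}$ in place of $e^{-1/4}$ \cite[Section 5]{BV23}.

\begin{atheorem}\label{athm:odd}
Theorems \ref{athm:where} and \ref{athm:size} hold with coefficients in $\Q^{\det}$, after replacing $e^{-1/4}$ by $e^{1/4}$.
\end{atheorem}

The even and odd Lie cases of Kontsevich's finite-dimensionality conjecture \cite[Section 7C]{Kontsevich} assert that $H_{2n-3-i}(\Out(F_n);M)=0$ for $n\gg i$, where $M=\Q$ and $M=\Q^{\det}$ respectively. In other words, the homology should drift away from the top degree. The even case fails for $i=1$ by \cite{KMP}. In both cases, we find that any drift of the bulk of the homology is at most logarithmic.

\begin{acorollary}\label{acor}
Let $M$ be $\Q$ or $\Q^{\det}$. For all sufficiently large $n$, there is an even integer $0\leq i\leq 4\log n$ such that
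\[\dim H_{2n-3-i}(\Out(F_n);M)\geq\frac{(n/e)^n}{3n^2(\log n)^3}.\]
\end{acorollary}

\begin{remark*}
We do not determine how the homology is distributed within the logarithmic window. In particular, we do not decide whether almost all of it lies in the single degree $2n-3$. The dimension of our chain complex is asymptotic to the upper bound in Theorem \ref{athm:size}, so improving that bound by this method would require information about the differential.
\end{remark*}

\begin{remark*}
Computing Euler characteristics of graph complexes by Gaussian integrals goes back to Kontsevich \cite{Kontsevich} and, for the version with symmetric functions, to Getzler--Kapranov \cite{GK}. Borinsky--Vogtmann \cite{BV20,BV23} applied this method to forested graphs and extracted asymptotics. Section \ref{sec:gf} adapts their count to keep track of the valence of a basepoint.
\end{remark*}

\begin{notation*}
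We fix $\eps\in\{1,-1\}$, and let $\Q^\eps$ denote $\Q$ if $\eps=1$ and $\Q^{\det}$ if $\eps=-1$. Logarithms are natural.
\end{notation*}

\section{The degree filtration}

In this section, we recall the degree theorem and use it to build a small chain complex for $\Aut(F_n)$.

\subsection{The spine of Auter space}
A \emph{based graph} is a finite connected graph $G$ with a distinguished vertex $v_0$, all other vertices having valence at least $3$. Loops and multiple edges are allowed, and automorphisms act on half-edges and fix $v_0$. A \emph{forest} in $G$ is a set $F$ of edges containing no cycle. If $G$ has rank $n$, its \emph{degree} is
\[\deg(G)\coloneqq 2n-\val(v_0)=\sum_{v\neq v_0}(\val(v)-2).\]

The spine $K_n$ of Auter space is a contractible cube complex on which $\Aut(F_n)$ acts; see \cite{HVrat}. Orbits of cubes correspond to isomorphism classes of pairs $(G,F)$, where $G$ is a based graph of rank $n$ without separating edges and $F$ is a forest in $G$. Such a cube is $[0,1]^F$ and its stabiliser is the finite group $\Aut(G,F)$. Its faces are obtained by collapsing edges of $F$ or removing them from $F$.

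Collapsing a forest does not increase the degree, so the cubes with $\deg(G)\leq d$ form a subcomplex $K_n^d$. Since $|F|$ is at most the number of vertices other than $v_0$, we have $\dim K_n^d\leq d$.

\begin{theorem}[Hatcher--Vogtmann \cite{HVcerf}]\label{thm:degree}
The complex $K_n^d$ is $(d-1)$-connected.
\end{theorem}

For this statement it does not matter whether separating edges are allowed, as collapsing all of them is a deformation retraction that does not increase the degree.

\subsection{A small chain complex}

\begin{definition}
For $n\geq1$, set
\[D_d(n)\coloneqq H_d\big(C_*(K_n^d,K_n^{d-1};\Q)\otimes_{\Aut(F_n)}\Q^\eps\big)
\qquad\text{and}\qquad
P_n(z)\coloneqq\sum_{\ell}\dim D_{2n-\ell}(n)\,z^\ell .\]
We also set $P_0(z)\coloneqq1$.
\end{definition}

Let $\ori(G,F)$ be the line $\det(\Q^F)$ if $\eps=1$ and $\det(\Q^F)\otimes\det H_1(G;\Q)$ if $\eps=-1$. We call $(G,F)$ \emph{orientable} if $\Aut(G,F)$ acts trivially on this line.

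\begin{lemma}\label{lem:small}
Let $n\geq1$.
\begin{enumerate}[(i)]
\item The $D_d(n)$ form a chain complex with homology $H_*(\Aut(F_n);\Q^\eps)$.
\item We have
\[P_n(z)=\sum_{(G,F)}(-1)^{|F|}(-z)^{\val(v_0)},\]
where the sum is over isomorphism classes of orientable pairs with $G$ a based graph of rank $n$, separating edges now being allowed.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:degree}, the cellular chain complex $C_*(K_n^d,K_n^{d-1};\Q)$ is exact below its top degree $d$. It consists of projective $\Q[\Aut(F_n)]$-modules because stabilisers are finite. It is therefore split exact below degree $d$, and remains so after tensoring with $\Q^\eps$. Thus the spectral sequence of the filtered complex $C_*(K_n;\Q)\otimes_{\Aut(F_n)}\Q^\eps$ has a single nonzero row on its first page, namely $D_*(n)$. This proves (i).

It also follows that $(-1)^d\dim D_d(n)$ is the Euler characteristic of the tensored relative complex. That complex has one generator in degree $|F|$ for each orientable pair $(G,F)$ such that $G$ has degree $d$ and no separating edge. As $d\equiv\val(v_0)\pmod 2$, it remains to see that a graph $G$ with a separating edge contributes zero in (ii). The forests in such a graph form a simplicial cone. Its augmented chain complex $\bigoplus_F\det(\Q^F)$ is acyclic, and stays acyclic after twisting by a character of $\Aut(G)$ and taking coinvariants.
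\end{proof}

To pass to $\Out(F_n)$ we use the next lemma. For $\eps=1$ it is due to Kawazumi \cite{Kawazumi}. The proof below is that of Conant--Hatcher--Kassabov--Vogtmann \cite{CHKV}, which works for both signs.

\begin{lemma}\label{lem:surj}
For $n\geq2$, the map $H_*(\Aut(F_n);\Q^\eps)\to H_*(\Out(F_n);\Q^\eps)$ is surjective.
\end{lemma}

\begin{proof}
The target is computed from the spine of Outer space \cite{CV}, whose cubes are indexed by pairs $(G,F)$ without a basepoint. Send such a pair to $\sum_v(\val(v)-2)\,(G,F,v)$, where $v$ is taken as the basepoint and the generator of $\ori(G,F)$ is unchanged. This is a chain map, because $\val(v)-2$ is additive when an edge is collapsed. Following it by the map that forgets the basepoint gives multiplication by $2n-2$.
\end{proof}

\section{A generating function}\label{sec:gf}

In this section, we express the polynomials $P_n(z)$ through a ratio of two formal Gaussian integrals.

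\subsection{Trees}
We use the standard calculus of symmetric functions; see \cite[Sections 7 and 8]{GK}. Let $M=(M(s))_{s\geq0}$ be a sequence of finite-dimensional $\Z/2$-graded representations of the symmetric groups $\mathfrak S_s$. Its \emph{characteristic} is
\[\mathrm{ch}(M)\coloneqq\sum_s\frac1{s!}\sum_{\sigma\in\mathfrak S_s}\mathrm{str}(\sigma\mid M(s))\prod_{\text{cycles $c$ of $\sigma$}}x_{|c|}\;\in\;\Q[[x_1,x_2,\ldots]],\]
where $\mathrm{str}$ is the supertrace. Let $\psi_k$ be the ring map with $\psi_k(x_j)=x_{jk}$, which raises the auxiliary variables $\hbar$ and $w$ to their $k$th powers. If $f=\mathrm{ch}(M)$ and $M(0)=0$, then the graded symmetric square and the graded symmetric algebra of $M$ have characteristics
\[h_2(f)\coloneqq\tfrac12(f^2+\psi_2f)\qquad\text{and}\qquad\Exp(f)\coloneqq\exp\Big(\sum_{k\geq1}\frac{\psi_kf}{k}\Big).\]

Given a pair $(G,F)$, cut $G$ at the midpoint of each edge not in $F$, and separate the half-edges at $v_0$. The pieces are trees, and we call the cut half-edges their \emph{leaves}. Each half-edge at $v_0$ gives one \emph{rooted tree}. This is either a single leaf, or an edge of $F$ ending at a vertex that carries at least two rooted trees. The other pieces are \emph{unrooted trees}, all of whose vertices have valence at least $3$.

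To a tree with labelled leaves and set $T$ of forest edges, assign the line $\det(\Q^T)$ in parity $|T|$. Let $y$ and $u$ be the characteristics of the sums of these lines over all rooted trees and all unrooted trees, respectively.

\begin{lemma}\label{lem:trees}
With $\mu$ the M\"obius function, we have
\[y=\sum_{d\geq1}\frac{\mu(d)}{d}\log(1+x_d)\qquad\text{and}\qquad u=x_1-(1+x_1)y+\tfrac12(x_1^2-x_2).\]
\end{lemma}

\begin{proof}
Collections of at least two rooted trees have characteristic $r\coloneqq\Exp(y)-1-y$. The recursive description of rooted trees says that $y=x_1-r$, the sign coming from the root edge. Hence $\Exp(y)=1+x_1$, and M\"obius inversion gives the first formula.

For any automorphism of a finite tree, the number of fixed vertices plus the number of fixed edges minus the number of fixed oriented edges is $1$. So $u$ is the corresponding signed sum of the characteristics of unrooted trees with a marked vertex, a marked forest edge, and a marked oriented forest edge. These are $r-h_2(y)$, $-h_2(r)$, and $-r^2$. Therefore
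\[u=r-h_2(y)-h_2(r)+r^2=r+\tfrac12(r^2-y^2)-\tfrac12\psi_2(r+y),\]
and we substitute $r=x_1-y$.
\end{proof}

\subsection{Gluing the leaves}
Give $x_k$ weight $k$ and $\hbar$ weight $2$. Every monomial of $u$ has weight at least $3$. Hence $u/\hbar$ has positive weight, and the series below have finitely many terms of each weight.

\begin{definition}
Let $\E$ be the weight-preserving linear functional
\[\E[f]\coloneqq\exp\Big(\sum_{k\geq1}\hbar^k\Big(\frac{\eps k}{2}\frac{\partial^2}{\partial x_k^2}+\frac{\partial}{\partial x_{2k}}\Big)\Big)f\;\Big|_{x_1=x_2=\cdots=0}.\]
It is the expectation for independent formal Gaussian variables $x_k$ of variance $\eps k\hbar^k$, with mean $\hbar^{k/2}$ for even $k$ and mean $0$ for odd $k$. Define polynomials $N_n(z)$ by
\begin{equation}\label{eq:N}
\sum_{n\geq0}N_n(z)(\eps\hbar)^n=\E\Big[\Exp(\eps u/\hbar)\prod_{k\geq1}(1+x_k)^{c_k}\Big],\qquad c_k\coloneqq\frac1k\sum_{j\mid k}\mu(k/j)(-z)^j .
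\end{equation}
\end{definition}

\begin{proposition}\label{prop:gf}
We have $N_0(z)=1$ and $N_n(z)=\sum_{j=0}^nN_j(0)\,P_{n-j}(z)$.
\end{proposition}

\begin{proof}
The first claim is the weight zero part of \eqref{eq:N}. For the second, Lemma \ref{lem:trees} shows that the product in \eqref{eq:N} is obtained from $\Exp(wy)$ by setting $w=-z$. We will interpret $\E[\Exp(\eps u/\hbar)\Exp(wy)]$ as a count of graphs.

The Hall inner product $\langle\mathrm{ch}(M),\mathrm{ch}(M')\rangle$ is the superdimension of $\bigoplus_s(M(s)\otimes M'(s))_{\mathfrak S_s}$. Multiplication by $x_k$ is adjoint to $k\,\partial/\partial x_k$, so
\begin{equation}\label{eq:wick}
\E[f]=\big\langle f,\;\Exp\big(\tfrac\hbar2(\eps x_1^2+x_2)\big)\big\rangle .
\end{equation}

Suppose that $\eps=1$. The second entry in \eqref{eq:wick} is then the characteristic of perfect matchings, with a factor $\hbar$ for each matched pair. A collection of rooted and unrooted trees with a perfect matching of their leaves is the same as a pair $(G,F)$ in which $G$ has a basepoint but need not be connected. After taking coinvariants, each orientable pair contributes
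\[(-1)^{|F|}\,w^{\val(v_0)}\,\hbar^{a-b},\]
where $a$ is the number of edges not in $F$ and $b$ is the number of unrooted trees. Other pairs contribute zero.

Suppose that $\eps=-1$. Each matched pair is now odd and changes sign when its two leaves are exchanged, and the parity of each unrooted tree is reversed. This multiplies the contribution by $(-1)^{a-b}$. It also tensors the line $\det(\Q^F)$ with
\[\det C_1(G/F)\otimes\det C_0(G/F,v_0),\]
where $C_*$ denotes rational cellular chains. For connected $G$ this factor is the character $\det H_1(G;\Q)$, by the exact sequence
\[0\longrightarrow H_1(G;\Q)\longrightarrow C_1(G/F)\longrightarrow C_0(G/F,v_0)\longrightarrow0 .\]

In both cases, the count is the product of a count for the component of $v_0$ and a count for the union of the other components. The latter is the value at $w=0$. A connected graph has rank $a-b$, so Lemma \ref{lem:small}(ii) identifies the former, at $w=-z$, with $\sum_nP_n(z)(\eps\hbar)^n$.
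\end{proof}

\section{The size of the complex}

In this section, we prove the following estimates for the complex $D_*(n)$.

\begin{theorem}\label{thm:size}
As $n\to\infty$:
\begin{enumerate}[(i)]
\item $P_n(1)\sim e^{-\eps/4}(n/e)^n$.
\item For fixed $z\geq1$, we have $P_n(z)=O\big(n^{z-1}(\log n)^{2z-1}(n/e)^n\big)$.
\end{enumerate}
\end{theorem}

We first integrate out $x_2,x_3,\ldots$, for which absolute estimates suffice. The cancellation that matters occurs in the remaining variable $x\coloneqq x_1$, and we capture it with a contour integral.

Throughout this section, $z$ is a fixed element of $\{0\}\cup[1,\infty)$. The letter $C$ denotes a constant which depends only on $z$ and may change from line to line. For an entire function $f$ we write $\|f\|\coloneqq\max_{|x|\leq9}|f(x)|$. We also set
\[S(x)\coloneqq(1+x)\log(1+x)-x=\tfrac12x^2+O(x^3).\]

\subsection{The higher variables}

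\begin{lemma}\label{lem:higher}
Taking the expectation in \eqref{eq:N} over the variables $x_k$ with $k\geq2$ gives
\[\exp\Big(\frac{x^2/2-S(x)}{\eps\hbar}\Big)\,(1+x)^{-z}\sum_{j\geq0}J_j(x)\,\hbar^j,\]
where the $J_j$ are entire, $J_0(x)=e^{\eps(x/2+x^2/4)}$, and $\|J_j\|\leq C^jj^{j/2}$ for $j\geq1$.
\end{lemma}

\begin{proof}
For $k\geq2$ write $x_k=\hbar^{k/2}\xi_k$. We may realise $\xi_k$ as the complex random variable $\eta_k+\sqrt{\eps k}\,g_k$, where the $g_k$ are independent standard real Gaussians and $\eta_k$ is $1$ for even $k$ and $0$ for odd $k$. By Lemma \ref{lem:trees}, the expression inside $\E$ in \eqref{eq:N} is the product of the first two factors in the statement and $e^R$, where
\[R=-\frac\eps\hbar\Big(\frac{x_2}{2}+(1+x)\sum_{d\geq2}\frac{\mu(d)}d\log(1+x_d)\Big)+\sum_{j\geq2}\frac{\eps\,\psi_ju}{j\hbar^j}+\sum_{k\geq2}c_k\log(1+x_k).\]
Expanding in $\hbar$, we get
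\[R=\tfrac12\eps x\xi_2+\sum_{a\geq1}\hbar^{a/2}R_a(x,\xi).\]
Say that a monomial $\xi_{k_1}\cdots\xi_{k_b}$ has \emph{length} $b$ and \emph{size} $k_1+\cdots+k_b$. The three terms of $R$ contribute the following monomials to $R_a$:
\begin{enumerate}[(1)]
\item $\xi_d^{\,b}$ with $d\geq2$ and $db=a+2$,
\item monomials of size $js$ and length at most $s$, where $j\geq2$, $s\geq3$, and $j(s-2)=a$,
\item $\xi_k^{\,b}$ with $k\geq2$ and $kb=a$.
\end{enumerate}
In each case the length is at most $a/2+2$, and the size is at most $3a$ and congruent to $a$ modulo $2$. In each weight, the absolute values of the coefficients of $y$ sum to at most $1$ and those of $u$ to at most $2$. Moreover $|c_k|\leq z^k$. So for $|x|\leq9$, the absolute values of the coefficients of $R_a$ sum to at most $C^a$.

The constant term of $\E[e^R]$ as a series in $\hbar^{1/2}$ is $\E[e^{\eps x\xi_2/2}]=e^{\eps(x/2+x^2/4)}$. For $q\geq1$, the coefficient of $\hbar^{q/2}$ is the entire function
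\begin{equation}\label{eq:coef}
\sum_{r=1}^q\frac1{r!}\sum_{a_1+\cdots+a_r=q}\E\big[e^{\eps x\xi_2/2}R_{a_1}\cdots R_{a_r}\big].
\end{equation}
This vanishes for odd $q$, since a monomial of odd size contains an odd power of some $\xi_k$ with $k$ odd.

A monomial $\xi_{k_1}\cdots\xi_{k_b}$ in $R_{a_1}\cdots R_{a_r}$ has length $b\leq q/2+2r\leq3q$ and size at most $3q$. The $L^{2b}$-norm of $\xi_k$ is at most $1+\sqrt{2bk}\leq3\sqrt{bk}$. H\"older's inequality with exponents $2,2b,\ldots,2b$ therefore gives, for $|x|\leq9$,
\[\big|\E[e^{\eps x\xi_2/2}\xi_{k_1}\cdots\xi_{k_b}]\big|\leq C\prod_{i=1}^b3\sqrt{bk_i}\leq C^qb^{b/2}\leq C^q(3q)^{q/4+r}.\]
There are fewer than $2^q$ compositions of $q$, and $\sum_r(3q)^r/r!\leq e^{3q}$. Thus \eqref{eq:coef} is bounded by $C^qq^{q/4}$ on $|x|\leq9$. Taking $q=2j$ finishes the proof.
\end{proof}

\subsection{The first variable}
Let $S^{1/2}$ be the square root of $S$ near $0$ that equals $x/\sqrt2+O(x^2)$. For an integer $p\geq0$ and an entire function $f$, set
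\[\gamma_p\coloneqq\frac{\Gamma(p+\frac12)}{\sqrt{2\pi}}\qquad\text{and}\qquad I_p(z,f)\coloneqq\Res_{x=0}\frac{f(x)\,(1+x)^{-z}}{S(x)^{p+1/2}}\,dx .\]
Stirling's formula gives $\gamma_p\sim(p/e)^p$.

\begin{lemma}\label{lem:laplace}
If $x$ is a formal Gaussian variable of mean $0$ and variance $t$, then
\[\E\big[e^{(x^2/2-S(x))/t}(1+x)^{-z}f(x)\big]=\sum_{p\geq0}\gamma_p\,I_p(z,f)\,t^p .\]
\end{lemma}

\begin{proof}
For small $\delta>0$, the left side is the asymptotic expansion as $t\to0^+$ of
\[\frac1{\sqrt{2\pi t}}\int_{-\delta}^{\delta}e^{-S(x)/t}(1+x)^{-z}f(x)\,dx .\]
Change variables to $s=S^{1/2}$. The coefficient of $s^{2p}$ in $(1+x)^{-z}f(x)\,dx/ds$ is $I_p(z,f)$, and $(2\pi t)^{-1/2}\int_{\mathbb R}s^{2p}e^{-s^2/t}\,ds=\gamma_pt^p$. Odd powers of $s$ contribute nothing.
\end{proof}

\begin{lemma}\label{lem:contour}
Let $f$ be an entire function.
\begin{enumerate}[(i)]
\item We have $|I_p(1,f)|\leq C\|f\|$ for all $p$, and $I_p(1,f)\to f(-1)$ as $p\to\infty$.
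\item For $z\geq1$, we have $|I_p(z,f)|\leq C\|f\|\,w_p$, where $w_p\coloneqq(p+3)^{z-1}(\log(p+3))^{2z-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute $1+x=e^\zeta$. Then
\[S=1+(\zeta-1)e^\zeta=\zeta^2g(\zeta),\qquad\text{where}\quad g(\zeta)=\int_0^1se^{s\zeta}\,ds .\]
The function $g$ is positive on the real axis, and its imaginary part is nonzero for $0<|\mathrm{Im}\,\zeta|\leq\pi$. Using the principal square root of $g$, we see that $S^{1/2}=\zeta\sqrt{g(\zeta)}$ is holomorphic near the strip $|\mathrm{Im}\,\zeta|\leq\pi$ and vanishes there only at $\zeta=0$. Hence
\[I_p(z,f)=\frac1{2\pi i}\oint f(e^\zeta-1)\,e^{(1-z)\zeta}\,S^{-p-1/2}\,d\zeta,\]
where we integrate anticlockwise around the rectangle
\[-\rho\leq\mathrm{Re}\,\zeta\leq2,\qquad|\mathrm{Im}\,\zeta|\leq\pi,\qquad\text{with}\quad e^\rho=(p+3)(\log(p+3))^2.\]
On this contour $|e^\zeta-1|\leq9$, and $S$ behaves as follows:
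\begin{enumerate}[(1)]
\item On the right side, $|S|\geq e^2-1>\pi$.
\item At $\zeta=t\pm i\pi$, we have $S=1+(1-t)e^t\mp i\pi e^t$. So $|S|\geq\pi$ for $t\geq0$. For $t\leq0$, we have $|S|\geq1+(1-t)e^t$ and $|\arg S|\leq\pi e^t$.
\item On the left side, $|S-1|\leq(\rho+5)e^{-\rho}=o(1/p)$. As $S^{1/2}$ is negative at $\zeta=-\rho$, the function $S^{-p-1/2}$ tends to $-1$ uniformly on this side.
\end{enumerate}
In particular, $|S^{-p-1/2}|\leq C$ on the contour for all $p$. The contour has length $O(\rho)$, and $|e^{(1-z)\zeta}|\leq e^{(z-1)\rho}$ on it when $z\geq1$. This proves (ii).

Now let $z=1$. The part of the contour with $\mathrm{Re}\,\zeta\geq0$ contributes $O(\pi^{-p})\|f\|$. The left side is traversed downwards, so by (3) its contribution is $O(\|f\|)$ and tends to $f(-1)$.

The two remaining segments are traversed in opposite directions. At the points $t\pm i\pi$, the values of $f(e^\zeta-1)$ agree and those of $S^{-p-1/2}$ are complex conjugates. By (2), their joint contribution is at most
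\[\frac{\|f\|}{\pi}\int_{-\rho}^0\big|\mathrm{Im}\,S^{-p-1/2}\big|\,dt\;\leq\;\|f\|\,(p+\tfrac12)\int_{-\infty}^0e^t\big(1+(1-t)e^t\big)^{-p}\,dt .\]
For $p\geq2$, substituting $s=pe^t$ turns the right side into
\[\|f\|\,\frac{p+\frac12}{p}\int_0^p\Big(1+\frac sp\log\frac{ep}{s}\Big)^{-p}ds .\]
The integrand is at most $(1+s/2)^{-2}$ and tends to zero pointwise. The integral thus tends to zero by dominated convergence, which proves (i).
\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof of Theorem \ref{thm:size}]
The variable $x$ has variance $\eps\hbar$, so Lemmas \ref{lem:higher} and \ref{lem:laplace} give
\[N_n(z)=\sum_{j=0}^n\eps^j\,\gamma_{n-j}\,I_{n-j}(z,J_j).\]
We have $\gamma_n/\gamma_{n-j}\geq2^{-j}\,n!/(n-j)!\geq(n/2e)^j$. Using $j\leq n$, it follows that
\[\sum_{j=1}^n\gamma_{n-j}\|J_j\|\leq\gamma_n\sum_{j=1}^n\Big(\frac{C}{\sqrt n}\Big)^j=o(\gamma_n).\]
Note that $J_0(-1)=e^{-\eps/4}$, that $I_p(0,f)=I_p(1,(1+x)f)$, and that $w_p$ is increasing in $p$. Lemma \ref{lem:contour} now yields
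\begin{equation}\label{eq:Nest}
N_n(1)=(e^{-\eps/4}+o(1))\gamma_n,\qquad N_n(0)=o(\gamma_n),\qquad|N_n(z)|\leq Cw_n\gamma_n\quad\text{for $z\geq1$}.
\end{equation}

It remains to pass from $N_n$ to $P_n$. By Proposition \ref{prop:gf}, for $n\geq1$,
\begin{equation}\label{eq:rec}
P_n(z)=N_n(z)-N_n(0)-\sum_{j=1}^{n-1}N_j(0)\,P_{n-j}(z).
\end{equation}
The sequence $\gamma_j$ is log-convex, so for $n\geq4$,
\[\sum_{j=1}^{n-1}\gamma_j\gamma_{n-j}\leq2\gamma_1\gamma_{n-1}+n\gamma_2\gamma_{n-2}=O(\gamma_n/n).\]

Suppose that $(b_n)$ is a positive nondecreasing sequence with $|N_n(z)|\leq Cb_n\gamma_n$, and let $B_n\coloneqq\max_{k\leq n}|P_k(z)|/(b_k\gamma_k)$. Then \eqref{eq:rec} gives
\[\frac{|P_n(z)|}{b_n\gamma_n}\leq C+\frac Cn\,B_{n-1},\]
so the sequence $B_n$ is bounded. Taking $b_n=w_n$ proves (ii). Taking $z=1$ and $b_n=1$ shows that $P_n(1)=O(\gamma_n)$. The sum in \eqref{eq:rec} is then $O(\gamma_n/n)$ for $z=1$, and (i) follows from \eqref{eq:Nest}.
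\end{proof}

\section{The homology of $\Out(F_n)$}

In this section, we deduce the results of the introduction from Theorem \ref{thm:size}. We treat both values of $\eps$ together, which also proves Theorem \ref{athm:odd}. Let $\Gamma_n$ be $\Out(F_n)$ or $\Aut(F_n)$. By Lemmas \ref{lem:small} and \ref{lem:surj},
\begin{equation}\label{eq:chain}
\dim H_d(\Out(F_n);\Q^\eps)\leq\dim H_d(\Aut(F_n);\Q^\eps)\leq\dim D_d(n).
\end{equation}
The theorem of Borinsky--Vogtmann \cite{BV23} says that
\begin{equation}\label{eq:BVeps}
\sum_d(-1)^d\dim H_d(\Out(F_n);\Q^\eps)\sim-e^{-\eps/4}\,\frac{(n/e)^n}{(n\log n)^2}.
\end{equation}

\subsection{The total dimension}
Summing \eqref{eq:chain} over $d$ bounds the total Betti numbers of both groups by $P_n(1)\sim e^{-\eps/4}(n/e)^n$. Together with \eqref{eq:BVeps}, this proves Theorem \ref{athm:size}.

\subsection{Concentration near the top degree}
Fix $c\geq1$. The polynomial $P_n$ has nonnegative coefficients, so \eqref{eq:chain} and Theorem \ref{thm:size}(ii) with $z=c$ give
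\begin{equation}\label{eq:tail}
\sum_{d\,\leq\,2n-c\log n}\dim H_d(\Gamma_n;\Q^\eps)\;\leq\;c^{-c\log n}P_n(c)\;\leq\;n^{c-1-c\log c+o(1)}(n/e)^n .
\end{equation}
By Theorem \ref{athm:size}, the total dimension of $H_*(\Gamma_n;\Q^\eps)$ is at least $n^{-2+o(1)}(n/e)^n$. The degrees in \eqref{eq:tail} therefore carry a proportion of at most $n^{1+c-c\log c+o(1)}$. For $c=4$, we have $5-4\log4<-0.54$. This proves Theorem \ref{athm:where}.

Finally, the Euler characteristic \eqref{eq:BVeps} is negative for large $n$, so the odd-degree Betti numbers of $\Out(F_n)$ sum to at least its absolute value. By \eqref{eq:tail} with $c=4$, the degrees $d\leq2n-4\log n$ contribute a negligible fraction of that value. At most $2\log n$ odd degrees $d$ satisfy $2n-4\log n<d\leq2n-3$. One of them must then have
\[\dim H_d(\Out(F_n);\Q^\eps)\geq\Big(\frac{e^{-\eps/4}}2-o(1)\Big)\frac{(n/e)^n}{n^2(\log n)^3}.\]
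As $e^{-1/4}/2>1/3$, Corollary \ref{acor} follows.

\end{document}
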